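# On the radius of analyticity of the capacity functional of the infinite cluster of a Boolean model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta_L(F)$ be the probability that a compact set $L\subset\mathbb R^d$, $d\ge2$, meets the infinite cluster of a Boolean model of balls with intensity measure $dx\,F(dr)$. Last, Penrose and Zuyev showed that for bounded radii $\theta_L$ is infinitely differentiable in the supercritical region.

We assume only that $F$ has a moment of some order $p>d$. We prove that $\theta_L$ extends to a bounded holomorphic function on a ball of complex measures around any percolating $F$. The radius of this ball is at least a constant times a fixed power of the distance from $F$ to the non-percolating measures. For bounded radii, it follows that the $n$th derivative of $t\mapsto\theta_L(tF)$ is at most $n!\,C^n(t-t_c)^{-\kappa n}$ near $t_c$, in every dimension. We also show that $\theta_L$ is Hölder continuous in $F$ across the phase transition, and that this fails for $p=d$.

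## 1 Introduction

In a spherical Boolean model, balls with independent radii are placed at the points of a Poisson process of intensity $t$ in $\mathbb R^d$. Above a critical intensity $t_c$ their union has an unbounded component $Z_\infty$. Its law is encoded by the capacity functional $\theta_L=\mathbb P\{Z_\infty\cap L\neq\varnothing\}$, with $L$ compact.

For bounded radii, Last, Penrose and Zuyev (2017) proved that $\theta_L$ is infinitely differentiable in the supercritical region, both in $t$ and in the radius measure. They also proved that it grows at least linearly at $t_c$. They asked about analyticity, about unbounded radii, and about the behaviour of the second derivative near $t_c$. Georgakopoulos and Panagiotis (2023) proved analyticity of the percolation function for planar Boolean models and for bond percolation on $\mathbb Z^d$. These results do not say how the derivatives grow as the critical point is approached.

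In this article we prove analyticity with a radius of convergence that shrinks only polynomially at the phase transition (Theorem 3.1). This holds in every dimension, in all directions in the space of radius measures, and under any moment condition of order $p>d$. It gives power-law bounds on derivatives of every order (Theorem 3.2). We also obtain Hölder continuity and two-sided power-law bounds for $\theta_L$ (Theorem 3.3). The condition $p>d$ cannot be weakened to $p=d$ (Proposition 3.4).

The main difficulty is to reach a finite-size criterion at a polynomial scale (Theorem 3.5). For comparison, the quantitative version of the theorem of Grimmett and Marstrand (1990) due to Duminil-Copin, Kozma and Tassion (2019) works on the lattice at scale $\exp(C|p-p_c|^{-2})$. Very recently Feng (2026) proved polynomial decay of the critical one-arm probability on $\mathbb Z^d$, using an inequality involving fixed paths. That is the closest relative of Theorem 3.5, but we do not use it.

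Our argument is an induction on scales. It starts from the gluing inequality conjectured by Kozma and Nitzan (2024) and proved in 2026. We also take from Kozma and Nitzan the idea of applying this inequality after conditioning on part of the configuration. The passage from good blocks to analyticity follows the strategy of Georgakopoulos and Panagiotis.

## 2 Preliminaries

Fix $d\ge2$. Let $B_r(x)$ be the closed ball of radius $r$ about $x$, and put $B_r=B_r(0)$. For $A\subset\mathbb R^d$, let $|A|$ be its volume and $A^{+r}$ its closed $r$-neighbourhood.

Let $\mathbf M_{\mathbb C}$ be the Banach space of complex measures on $(0,\infty)$ with finite norm
$$\|G\|:=\int(1+r)^d\,|G|(dr),$$
and let $\mathbf M$ be its cone of nonnegative measures. For $p>d$ and $\Lambda\ge1$ put
$$\mathbf M(p,\Lambda):=\Big\{F\in\mathbf M:\int(1+r)^p\,F(dr)\le\Lambda\Big\}.$$

For $F\in\mathbf M$, let $\Phi$ be a Poisson process with intensity $dx\,F(dr)$ under $\mathbb P=\mathbb P_F$. We identify $(x,r)$ with the *open* ball of centre $x$ and radius $r$, called a grain. Using open balls does not affect $\theta_L$. Almost surely every bounded set meets only finitely many grains.

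The components of the union of the grains are the *clusters*, and $Z_\infty$ is the union of the unbounded ones. Put
$$\theta_L(F):=\mathbb P_F\{L\cap Z_\infty\ne\varnothing\},\qquad \theta:=\theta_{\{0\}},\qquad t_c(F):=\sup\{t:\theta(tF)=0\}.$$
The distance from $F$ to the non-percolating measures is
$$\Delta(F):=\inf\{\|F-F'\|:F'\in\mathbf M,\ \theta(F')=0\}.$$
For the Mecke identity and the Harris–FKG inequality, see Last and Penrose (2017).

**Lemma 2.1.** *There are $a,c,C>0$, depending only on $d,p,\Lambda$, such that the following hold for $F\in\mathbf M(p,\Lambda)$. If $\theta(F)>0$, then with probability at least $c$ the ball $B_a$ lies in a grain of radius at most $1/a$. If $\varnothing\ne L\subset B_\rho$ and $\rho\ge1$, then*
$$\theta(F)\le\theta_L(F)\le C\rho^d\theta(F).\tag{2.1}$$

*Proof.* If $\theta(F)=0$, the open set $Z_\infty$ is almost surely empty. Otherwise $\int r^dF(dr)$ is at least a positive constant depending only on $d$, by Gouéré (2008). Radii outside $(3a,1/a]$ contribute at most $\Lambda(3a)^d+\Lambda a^{p-d}$ to this integral. Taking $a$ small gives the first assertion. Harris–FKG then gives $\theta\ge c\,\theta_{B_a}$, and (2.1) follows by covering $B_\rho$. ∎

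For a configuration $\varphi$ of grains, $\varphi_D$ consists of the grains centred in $D$. Let $Z_W(\varphi)$ be the union of the clusters meeting $W$, and let $\mathcal C_W(\varphi)$ be the set of their grains. We write $W\leftrightarrow A$ if $Z_W\cap A\neq\varnothing$.

An *environment* is a random configuration $\Psi=\varphi+\Phi_D$, with $\varphi$ finite and deterministic and $D$ a bounded Borel set. It is *fresh on* $U$ if $U\subset D$ and $\varphi_U$ is empty. Conditioning on the grains centred in a Borel set produces another environment. We always define such conditional probabilities by integrating out the other grains. A *target* is a measurable increasing family $\mathcal T$ of nonempty finite configurations.

The next result is the Kozma–Nitzan inequality for Poisson processes. The proof is an adaptation of the one for finite hypergraphs in OpenAI (2026, Section 2), which also credits an earlier proof for graphs to Leder; see Gouéré (2026) for an exposition. Its resampling step goes back to van den Berg, Häggström and Kahn (2006).

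**Proposition 2.2.** *For every environment, target $\mathcal T$, and nonempty Borel sets $W,A$,*
$$\mathbb P\{W\leftrightarrow A,\ \mathcal C_W\in\mathcal T\}\ge\mathbb P\{W\leftrightarrow A\}\inf_{x\in A}\mathbb P\{\mathcal C_x\in\mathcal T\}.\tag{2.2}$$

*Proof.* Since $Z_W$ is open, monotone convergence reduces us to $A=\{a_1,\dots,a_k\}$. Form a graph $\mathsf G$ whose vertices are the grains, $a_0:=W$, and $a_1,\dots,a_k$. Join each grain to every vertex it meets. Contract each component of the deterministic part of $\mathsf G$ to one vertex.

We may assume that $a_0,\dots,a_k$ remain distinct. Indeed, duplicates in $A$ can be dropped, and (2.2) is obvious if $a_0=a_i$. Let $\mathsf C_x$ be the component of $x$. Its grains form $\mathcal C_W$ if $x=a_0$, and include $\mathcal C_x$ if $x\in A$.

Let $\mathsf G^S$ be obtained by deleting a set $S$ of possible vertices together with all their neighbours. We use the usual Markov property, a consequence of the Mecke identity: given that the components of some deterministic vertices in $\mathsf G^S$ have union $K$, the graph $\mathsf G^K$ has its unconditional law.

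Put $X_j=\{a_1,\dots,a_j\}$ and $E_j=\{\mathsf C_{a_j}\cap X_{j-1}=\varnothing\}$. For $x\in\{a_0,\dots,a_k\}$ put $h_j(x)=\mathbb P\{x\in\mathsf C_{a_j}\mid E_j\}$. The matrix $(h_j(a_i))_{i,j\ge1}$ is triangular with unit diagonal. Hence there are numbers $\alpha_i$ such that
$$\mathcal Lg:=g(a_0)-\sum_{i\ge1}\alpha_i\,g(a_i)$$
vanishes on every $h_j$. The function $\sum_j\mathbb P(E_j)h_j(x)$ is the probability that $\mathsf C_x$ meets $X_k$, so $\sum_i\alpha_i=\mathbb P\{W\leftrightarrow A\}$.

Let $f\ge0$ be bounded and increasing on the vertex sets that neither meet nor neighbour $X_j$. Put
$$g_{j,f}(x)=\mathbb E[f(\mathsf C_x);\,\mathsf C_x\cap X_j=\varnothing].$$
We show $\mathcal Lg_{j,f}\ge0$ by downward induction on $j$. The case $j=k$ is clear. For the step from $j$ to $j-1$, put
$$c_f(x)=\operatorname{Cov}\big(f(\mathsf C_{a_j}),\mathbf 1\{x\in\mathsf C_{a_j}\}\mid E_j\big).$$
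Since $g_{j-1,f}-g_{j,f}-\mathbb P(E_j)c_f$ is a multiple of $h_j$, it suffices to prove $\mathcal Lc_f\ge0$.

In $\mathsf G^S$, let $K_S$ be the union of the components of $X_{j-1}$, and let $\mathsf C^S$ be the component of $a_j$. Put $\psi(K)=\mathbb Ef(\mathsf C^K)$, and $Tf(S)=\mathbb E\psi(K_S)$ for $S\ni a_j$. For $S$ neither meeting nor neighbouring $X_j$, put
$$\hat f(S)=\mathbb E[\psi(K_S)-f(\mathsf C^S);\,a_j\notin K_S]=\mathbb E[f(\mathsf C^{K_S})-f(\mathsf C^S);\,a_j\notin K_S].$$
Enlarging $S$ shrinks $K_S$ and $\mathsf C^S$. Also $\mathsf C^S\subset\mathsf C^{K_S}$ when $a_j\notin K_S$. So $Tf$ and $\hat f$ are nonnegative and increasing.

Given $K_\varnothing=K\not\ni a_j$, the covariance in question is the conditional mean of
$$(\psi(K)-f(\mathsf C_{a_j}))\,\mathbf 1\{x\notin K\cup\mathsf C_{a_j}\}.$$
Average this by conditioning on $\mathsf C_x$. The law of total covariance then gives
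$$c_f=c_{Tf}+g_{j,\hat f}/\mathbb P(E_j).$$
Hence $\mathcal Lc_f\ge\mathcal Lc_{T^nf}$ for every $n$. With positive probability $\Phi_D$ is empty, and then $K_S=X_{j-1}$ for every $S$. So $T$ contracts oscillations by a fixed factor, and $c_{T^nf}\to0$. This completes the induction.

If $f$ is the indicator of having at least two vertices, then $c_f$ is a positive multiple of $h_j-\mathbf 1_{\{a_j\}}$. Thus $\alpha_j\ge0$. Finally, apply $\mathcal Lg_{0,f}\ge0$ to the indicator that a component meets $A$ and its grains form a member of $\mathcal T$. ∎

## 3 Main results

### 3.1 Analyticity of the capacity functional

**Theorem 3.1.** *Let $p>d$ and $\Lambda\ge1$. There are $\kappa=\kappa(d,p)\ge1$ and $c=c(d,p,\Lambda)>0$ with the following property. Let $F\in\mathbf M(p,\Lambda)$ with $\theta(F)>0$, and let $L$ be compact. Then there is a holomorphic function on*
$$\{G\in\mathbf M_{\mathbb C}:\|G\|<c\,\theta(F)^\kappa\}\tag{3.1}$$
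*which equals $\theta_L(F+G)$ whenever $F+G\in\mathbf M$. Its modulus is bounded by a constant $C_L$ depending only on $d$ and $L$.*

The proof is in Section 5. By (3.4) below, the radius in (3.1) is at least a constant times $\Delta(F)^{\kappa p/(p-d)}$. The perturbation $G$ need not be dominated by $F$, and needs only a $d$th moment.

**Theorem 3.2.** *Let $0\ne F\in\mathbf M$ have a finite moment of order $p>d$. Let $L$ be compact and $T>t_c:=t_c(F)$. Then $t\mapsto\theta_L(tF)$ is real analytic on $(t_c,\infty)$, and there is $C<\infty$ such that*
$$\Big|\frac{d^n}{dt^n}\theta_L(tF)\Big|\le n!\,C^n\,\theta(tF)^{-\kappa n},\qquad n\ge1,\quad t_c<t\le T.$$
*If $p\ge5d-3$, which we may assume when the radii are bounded, then also*
$$\Big|\frac{d^n}{dt^n}\theta_L(tF)\Big|\le n!\,C^n\,(t-t_c)^{-\kappa n},\qquad n\ge1,\quad t_c<t\le T.\tag{3.2}$$

*Proof.* Apply Theorem 3.1 at $tF$, and then Cauchy's estimate in the direction $F$. Under a finite moment of order $5d-3$, Duminil-Copin, Raoufi and Tassion (2020) proved that $\theta(tF)\ge c(t-t_c)$ on $[t_c,T]$ for some $c>0$. For bounded radii this is due to Last, Penrose and Zuyev (2017). This gives (3.2). ∎

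### 3.2 Bounds for the capacity functional

**Theorem 3.3.** *Let $L\neq\varnothing$ be compact, and put $\alpha=1/(2\kappa)$. There are $c,C>0$, depending only on $d,p,\Lambda,L$, such that for all $F,F'\in\mathbf M(p,\Lambda)$,*
$$|\theta_L(F)-\theta_L(F')|\le C\|F-F'\|^{\alpha},\tag{3.3}$$
$$c\,\Delta(F)^{p/(p-d)}\le\theta_L(F)\le C\Delta(F)^\alpha.\tag{3.4}$$
*In particular, if $F\ne0$ then $\theta_L(t_cF)=0$ and $\theta_L(tF)=O((t-t_c)^\alpha)$ as $t\downarrow t_c$.*

The last conclusion is a consequence of Theorem 3.1. So the next result shows that neither theorem extends to $p=d$.

**Proposition 3.4.** *There is $F\in\mathbf M$ such that $\limsup_{t\downarrow t_c}(t-t_c)^{-\alpha}\theta(tF)=\infty$ for every $\alpha>0$.*

Both results are proved in Section 6.

### 3.3 A finite-size estimate

Suppose that the radii are at most $b$. For $r\ge10b$ define
$$\zeta(r):=\sup\mathbb P\{W\leftrightarrow B_r\text{ and }W\not\leftrightarrow B_r(x')\text{ in }\varphi+\Phi_{B_{10r}}\}.$$
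The supremum is over $|x'|=3r$, Borel sets $W$ disjoint from $B_{10r}$, and finite configurations $\varphi$ with radii at most $b$ and centres outside $B_{10r}$.

For $b=1$ and $r\ge1$, let $\mathcal A_r(x)$ be the event $Z_x\not\subset B_{r-1}(x)$. It is determined by the grains centred in $B_r(x)$. Put $\mathcal A_r=\mathcal A_r(0)$ and $\pi(r)=\mathbb P(\mathcal A_r)$.

**Theorem 3.5.** *Let $h\ge1$ and $\zeta_0>0$. There are $\eta\in(0,1)$ and $C_*<\infty$, depending only on $d,h,\zeta_0$, with the following property. Let $F$ be supported on $(0,1]$ with total mass at most $M$. If some $R\ge1$ satisfies*
$$\pi(R)\ge C_*R^{-\eta}(MR^d)^{\eta/h},\tag{3.5}$$
*then $\zeta(r)\le\zeta_0$ for some $r\in[10,R]$.*

The weak dependence on $M$ is what allows us to treat every $p>d$.

## 4 A preparatory result and the proof of Theorem 3.5

Each use of (2.2) costs the probability that a given point lies in a large cluster. The key result of this section, Proposition 4.1, removes this cost when $\pi$ decays slowly.

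Throughout the section all radii are at most $1$ and (3.5) holds. We shall choose an integer $P>400$ and then a large $K_0$, both depending only on $d,h$. We assume $0<\eta\le1/(20P^2)$ and put $\xi=\eta/h$. The value of $\eta$ and a number $\ell_0\ge1$ are fixed in Section 4.6.

### 4.1 Choice of a scale

Put $V_r(x)=M|Z_x(\Phi_{B_r(x)})|$ and $V_r=V_r(0)$. Counting the grains of volume at most $v/M$ that cover $0$ gives $\mathbb P\{0<V_r\le v\}\le v$. Hence
$$\mathbb E[V_r^{-\xi};0<V_r\le v]\le2v^{1-\xi},\qquad\mathbb E[V_r^{-\xi};V_r>0]\le2.$$
The function $Y(r)=r^\eta\,\mathbb E[V_r^{-\xi};\mathcal A_r]$ is continuous by dominated convergence. Let $\ell$ maximise it on $[1,R]$. Since $V_R\le M|B_{2R}|$, a large choice of $C_*$ ensures $Y(\ell)\ge4\ell_0^\eta$. In particular $\ell\ge\ell_0$.

Let $\tilde{\mathbb P}$ be the probability measure with density proportional to $V_\ell^{-\xi}\mathbf 1_{\mathcal A_\ell}$. Let $\mu$ be a median of $V_\ell$ under $\tilde{\mathbb P}$, and put
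$$\omega:=\mathbb E[(\mu/V_\ell)^\xi;\mathcal A_\ell].$$
For $1\le r\le\ell$ and every event $E$,
$$\mathbb E[(\mu/V_r)^\xi;\mathcal A_r]\le(\ell/r)^\eta\omega,\tag{4.1}$$
$$\mathbb P(E\cap\mathcal A_\ell\cap\{V_\ell\ge\mu\})\ge(\tilde{\mathbb P}(E)-\tfrac12)\,\omega.\tag{4.2}$$
In particular $\pi(r)\ge\omega/2$.

By (4.1) and Jensen's inequality, $\tilde{\mathbb E}\log(V_\ell/V_r)\le h\log(\ell/r)$. Markov's inequality and (4.2) give
$$\mathbb P(\mathcal A_r\cap\{V_r\ge\mu(r/\ell)^{4h}\})\ge\omega/4.\tag{4.3}$$
Finally $2\mu^{1-\xi}\ge\ell^{-\eta}Y(\ell)/2\ge2\ell^{-\eta}$. So $\mu^\xi\ge\ell^{-\eta}$, and
$$\omega\ge\ell^{-2\eta}.\tag{4.4}$$

### 4.2 The inductive statement

For a scale $r$ write $K=\ell/r$. Call $\beta$ *admissible at $r$* if $K^{-1}\le\beta\le K^{-1/(2P)}$. Given an environment and a target, put
$$u_r(y)=\mathbb P\{Z_y\not\subset B_{r-1}(y),\ \mathcal C_y\in\mathcal T\}.$$

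**Proposition 4.1.** *Let $1\le r\le\ell/K_0$ and let $\beta$ be admissible at $r$. The following hold for every environment $\Psi$ and target $\mathcal T$.*

**(T)** *Let $A$ be compact with diameter at most $\ell K$, and let $\operatorname{dist}(W,A)\ge r$. Suppose that $\Psi$ is fresh on $A^{+3r}$, that $u_r\ge\beta\omega$ on $A^{+r}$, and that $\mathbb P\{W\leftrightarrow A\}\ge\beta$. Then $\mathbb P\{\mathcal C_W\in\mathcal T\}\ge\beta^{40}$.*

**(H)** *Suppose that $\Psi$ is fresh on $B_{3r}(y)$ and that the mean of $u_r$ over $B_r(y)$ is at least $\beta\omega$. Then $\mathbb P\{\mathcal C_y\in\mathcal T\}\ge\beta^{40}\omega$.*

Since $K_0$ is large, a factor $\beta$ absorbs any constant depending on $d,h,P$. We first record a consequence of (T).

**Lemma 4.2.** *Suppose that (T) holds at a scale $r\in[1,\ell/K_0]$.*

*(i) Let $\beta$ be admissible, and let $m>0$ satisfy $\mathbb P(\mathcal A_r\cap\{V_r\ge m\})\ge\beta\omega$. Let $x\in B_\rho$, $n\in\mathbb N$ and $\rho'=\rho+10nr\le\ell$. Consider the event that $Z_x(\Phi_{B_{\rho'}})$ leaves $B_{\rho'-1}$ but has volume less than $m/M$ outside $B_\rho$. Given $\Phi_{B_\rho}$, it has probability at most $\exp(-n\beta^{40})$.*

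*(ii) We have $\mathbb P(\mathcal A_r\cap\{V_r>\mu\})\le K^{-1/80}\omega$ and $\pi(r)\le2K^\eta\omega$.*

*Proof.* (i) Reveal $n$ successive shells of width $10r$. At each step let $A$ be the middle sphere of the new shell. Let $\mathcal T$ be the property of covering volume at least $m/M$ outside $B_\rho$. Then $u_r\ge\beta\omega$ on $A^{+r}$. By (T), given the earlier shells, either $x\leftrightarrow A$ has probability less than $\beta$, or $\mathcal C_x\in\mathcal T$ has probability at least $\beta^{40}$. In both cases $\{x\leftrightarrow A,\ \mathcal C_x\notin\mathcal T\}$ has conditional probability at most $1-\beta^{40}$. Multiply these bounds.

(ii) If the first inequality fails, then (i) applies with $\beta=K^{-1/80}$, some $m>\mu$, $\rho=r$ and $n=\lfloor(K-1)/10\rfloor$. Using $V_r\le V_\ell$ and (4.1), we get
$$\omega/2\le\mathbb E[(\mu/V_\ell)^\xi;\mathcal A_\ell,V_\ell\le\mu]\le K^\eta\omega\exp(-nK^{-1/2}).$$
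This is false for $K\ge K_0$. The second inequality follows from the first and (4.1). ∎

We begin the induction. If $\ell<K^{2P}$, then $\omega\ge\beta$ by (4.4), and (T) follows from (2.2). For (H), the set $\{u_r\ge\beta\omega/2\}$ occupies a fraction at least $\beta\omega/2$ of some sphere about $y$ of radius at most $r$. By rotation invariance, $Z_y$ meets this set with probability at least $\pi(2r)\beta\omega/2$. Now (2.2) gives $\mathbb P\{\mathcal C_y\in\mathcal T\}\ge\beta^2\omega^3/8\ge\beta^{40}\omega$.

From now on, fix $r$ with $K=\ell/r\ge K_0$ and $\ell\ge K^{2P}$. Assume Proposition 4.1 at all scales in $[1,r/2]$. Note that every number in $[K^{-P},K^{-1}]$ is admissible at every scale in $[\ell K^{-2P},\ell K^{-P}]$.

### 4.3 Seeds

The next lemma provides a set of *seeds* in a small ball. Any substantial subset of the seeds is easy to reach from outside.

**Lemma 4.3.** *There is $k\ge50$, depending only on $d,h$, such that the following holds if $P$ is a sufficiently large multiple of $203$. There are scales $s$ and $w=K^{203}s$ in $[\ell K^{-2P},\ell K^{-P}]$, and a random set $S\subset B_s$. This set is determined by $\Phi_Q$, where $Q=B_{2s}$, and is covariant under rotations. Moreover:*

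*(a) If $x\in S$ then $\mathcal A_s(x)$ occurs. For $x\in B_s$, we have $\mathbb P(\mathcal A_w(x)\cap\{x\notin S\})\le3K^{-5}\omega$.*

*(b) We have $\pi(s)\le K^{1/(2P)}\omega$ and $\mathbb E|S|^2\le K^{1/(2P)}\omega^2|B_s|^2$.*

*(c) For every value of $\Phi_Q$ and every Borel $T\subset S$ with $|T|\ge K^{-10}\omega|B_s|$,*
$$\mathbb P\{y\leftrightarrow T\text{ in }\Phi_{B_w}\mid\Phi_Q\}\ge K^{-k}\omega\quad\text{for all }y\in\Gamma:=\{w/4\le|y|\le3w/5\}.$$

*Proof.* Put $r_i=\ell K^{-2P+203i}$ for $0\le i\le P/203$. Let $m_i$ be the largest $m$ with
$$\mathbb P(\mathcal A_{r_i}\cap\{V_{r_i}\ge m\})\ge K^{-5}\omega.$$
By (4.3) and Lemma 4.2(ii), $\mu K^{-8hP}\le m_i\le\mu$. Hence $m_{i+1}\le K^{1624h}m_i$ for some $i$. Set $s=r_i$ and $w=r_{i+1}$.

For $x\in B_s$, let $E_x$ be the event that $Z_x(\Phi_{B_{w/2}})$ has total volume at most $m_{i+1}/M$ and has volume at least $m_i/M$ in $\Gamma$. Define
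$$S=\{x\in B_s:\mathbb P(E_x\mid\Phi_Q)\ge K^{-6}\}.$$

The bound on $\pi(s)$ follows from Lemma 4.2(ii). The event $\mathcal A_s(x)$ contains $E_x$ and is determined by $\Phi_Q$. By the definition of $m_{i+1}$, and Lemma 4.2(i) at scale $s$ with $\rho=w/4$ and $n=\lfloor K^{203}/40\rfloor$,
$$\mathbb P(\mathcal A_w(x)\setminus E_x)\le K^{-5}\omega+\pi(s)e^{-K^2}.$$
Also $\mathbb P(E_x\cap\{x\notin S\})\le K^{-6}\pi(s)$. This proves (a).

If $|x-x'|=3v$, then $\mathbb P\{x,x'\in S\}\le4(\ell/v)^{4\eta}\omega^2$. For $v\ge1$ this follows from the independence of $\mathcal A_v(x)$ and $\mathcal A_v(x')$ and from Lemma 4.2(ii). For $v<1$ it follows from (4.4). Integrate over $x,x'\in B_s$ and use $8P\eta\le2/(5P)$ to obtain (b).

For (c), fix $\Phi_Q$ and let $g(y)$ be the probability in question. Summing over the clusters of $\Phi_{B_{w/2}}$ gives
$$|Z_T\cap\Gamma|\ge K^{-1624h}\,|\{x\in T:E_x\text{ occurs}\}|.$$
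Thus $\int_\Gamma g\ge K^{-1624h-6}|T|$. Put $r'=w/100$. Some ball $B_{r'/2}(y_0)$ with $y_0\in\Gamma$ therefore has $g$-mean at least $K^{-j}\omega$, where $j\ge0$ depends only on $d,h$.

Apply (H) at scale $r'$, with the target of meeting $T$. It gives $g\ge K^{-40(j+1)}\omega$ at every point of $B_{r'/2}(y_0)$. Consequently $g$ has mean at least $K^{-40(j+1)-1}\omega$ on $B_{r'/2}(y_1)$ whenever $|y_1-y_0|\le r'/2$. A number of such steps depending only on $d$ reaches every point of $\Gamma$.

The final exponent $k$ does not depend on $P$. All the densities used are admissible once $P\ge k$. ∎

We now fix $P$ to be a multiple of $203$ with $P\ge40k+52$. Write $Q(z)$ and $S(z)$ for the same objects centred at $z$.

### 4.4 Reaching the seeds

Let $\Psi$ be an environment and $W$ a Borel set. Let $f$ be a $1$-Lipschitz function with $f\le0$ on $W$. Assume that $\Psi$ is fresh on $\{0\le f\le r\}$ and that this set has diameter at most $2\ell K$. Fix $t\in[0,5w)$ and put
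$$n=\lfloor r/(5w)\rfloor-2\ge K^{P-2},\qquad t_j=t+5wj,\qquad\Psi_j=\Psi_{\{f\le t_j+2w\}}.$$
The event $\Omega_0=\{W\leftrightarrow\{f\ge w\}\}$ is determined by $\Psi_0$. Put $q=\mathbb P(\Omega_0)$.

For $1\le j\le n$, let $G_j\subset\{f=t_j\}$ be a $3w$-separated set of *centres*. There are at most $K^{3dP}$ centres in total. We shall choose them using the following covering fact. Any subset of $\{f=t_j\}$ has $N_d$ subsets, each $3w$-separated, whose $w/3$-neighbourhoods together cover it. Here $N_d$ depends only on $d$.

Let $U_j$ be the event that $W\leftrightarrow B_{w/3}(z)$ in $\Psi_j$ for some $z\in G_j$. A path can be stopped on first entering one of these balls. So $U_j$ is unaffected by deleting the grains centred in the balls $Q(z)$, $z\in G_j$.

On $U_j$, let $z_j$ be the first centre, in a fixed order, whose ball is reached after this deletion. Then
$$(\Psi_{j-1},U_j,z_j)\text{ is independent of }(\Psi_{Q(z)})_{z\in G_j}.\tag{4.5}$$

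Let $J$ be a set of centres, and let $\mathcal F_J$ be generated by $\Psi_{Q(z)}$, $z\in J$. Suppose we are given $\mathcal F_J$-measurable sets $T(z)\subset S(z)$ for $z\in J$. Call $z\in J$ *rich* if $|T(z)|\ge K^{-10}\omega|B_s|$. Define:

- $I_j$, the event that $W\leftrightarrow B_{w/3}(z)$ in $\Psi_j$ for some rich $z\in J\cap G_j$;
- $H_j$, the event that $W\leftrightarrow T(z)$ in $\Psi_j$ for some $z\in J\cap(G_1\cup\dots\cup G_j)$, with $H_0=\varnothing$.

**Lemma 4.4.** *We have $\sum_{j=1}^n\mathbb P(I_j\setminus H_{j-1})\le2K^{-50}nq$.*

*Proof.* Given $\mathcal F_J$ and $\Psi_{j-1}$, apply (T) at scale $w/100$ to $\Psi_j$. Take for $A$ the union of the spheres $\partial B_{w/3}(z)$ over rich $z\in J\cap G_j$. The target is to meet one of the corresponding sets $T(z)$. Lemma 4.3(c) supplies the density $K^{-k}\omega$. Hence
$$\mathbb P(I_j\mid\mathcal F_J,\Psi_{j-1})\le K^{-k}\mathbf 1_{\Omega_0}+K^{40k}\,\mathbb P(H_j\mid\mathcal F_J,\Psi_{j-1}).$$
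Integrate over the complement of $H_{j-1}$ and sum. The events $H_j$ increase and lie in $\Omega_0$. So the result is at most $(nK^{-k}+K^{40k})q\le2K^{-50}nq$. ∎

**Lemma 4.5.** *Let $\beta$ be admissible at $r$. Suppose that $u_r$ has mean at least $\beta^2\omega$ on $B_s(z)$ for every centre $z$, and that $\sum_j\mathbb P(U_j)\ge\beta^5nq$. Then $\mathbb P\{\mathcal C_W\in\mathcal T\}\ge\beta^{36}q/2$.*

*Proof.* We may assume $q>0$. Put $\lambda=\beta^4$ and
$$S^*(z)=\{x\in S(z):\mathbb P\{\mathcal C_x\in\mathcal T\mid\Psi_{Q(z)}\}\ge2\lambda\}.$$
By Lemma 4.3(a), for $x\in B_s(z)$,
$$u_r(x)\le\mathbb P\{x\in S^*(z)\}+3K^{-5}\omega+2\lambda\pi(s).$$
Since $\pi(s)\le\omega/\beta$, we get $\mathbb E|S^*(z)|\ge\beta^2\omega|B_s|/2$. By Lemma 4.3(b) and the Paley–Zygmund inequality, the event
$$O_z=\{|S^*(z)|\ge\beta^3\omega|B_s|\}$$
has probability at least $\beta^6$.

For a set $J$ of centres and $z\in J$, take
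$$T(z)=\{x\in S^*(z):\mathbb P\{\mathcal C_x\in\mathcal T\mid\mathcal F_J\}\ge\lambda\}.$$
Given $\Psi_{Q(z)}$, each point of $S^*(z)$ belongs to $T(z)$ with probability at least $\lambda$. So $|T(z)|\ge\lambda|S^*(z)|/2$ with conditional probability at least $\lambda/2$. Thus, for every $J\ni z$,
$$\mathbb P\{z\text{ is rich for }J\mid\Psi_{Q(z)}\}\ge\lambda/2\quad\text{on }O_z.\tag{4.6}$$

Richness may be correlated with the route taken by $Z_W$. To deal with this we make $J$ sparse and random. Put $m=\lceil K^5\rceil$ and include each centre in $J$ independently with probability $1/m$. Let $g_z(\Psi)$ be the probability over $J$, given $z\in J$, that $z$ is rich.

Colour the centres other than $z$ independently and uniformly with $m$ colours. Let $J_i$ consist of $z$ and the centres of colour $i$. Then $mg_z$ is the average over colourings of $\sum_i\mathbf 1\{z\text{ is rich for }J_i\}$. Given the colouring and $\Psi_{Q(z)}$, these indicators are independent. By Jensen's inequality and (4.6),
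$$\mathbb E[e^{-mg_z}\mid\Psi_{Q(z)}]\le e^{-m\lambda/4}\quad\text{on }O_z.$$
So the event that some centre satisfies both $O_z$ and $g_z<\lambda/8$ has probability at most $K^{3dP}e^{-K/8}$. This event is independent of $\Omega_0$.

Let $X$ count the $j$ for which $U_j$ occurs, $z_j\in J$, and $z_j$ is rich. By (4.5),
$$\mathbb EX\ge\frac{\lambda}{8m}\Big(\beta^6\sum_j\mathbb P(U_j)-nqK^{3dP}e^{-K/8}\Big)\ge\frac{2\beta^{16}nq}{m}.$$
Lemma 4.4, averaged over $J$, gives $\mathbb E[X;H_n^c]\le2K^{-50}nq\le\beta^{16}nq/m$.

The variable $X$ vanishes off $\Omega_0$. Given $\Psi$, it is dominated by a binomial variable with parameters $n$ and $1/m$. Thus $\mathbb EX^2\le2qn^2/m^2$, and Cauchy–Schwarz gives $\mathbb P(H_n)\ge\beta^{32}q/2$. To finish, apply (2.2) given $J$ and $\mathcal F_J$, with $A=\bigcup_{z\in J}T(z)$. ∎

### 4.5 Proof of Proposition 4.1

For (T), take $f=r-\operatorname{dist}(\cdot,A)$ and $t=0$. A path from $W$ to $A$ meets each level $\{f=t_j\}$. By the covering fact we can choose $G_j$ with $\mathbb P(U_j)\ge\beta/N_d$. Since $q\ge\beta$, Lemma 4.5 gives (T).

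For (H), take $W=\{y\}$ and $f=|\cdot-y|$. Then $\omega/2\le q\le\omega/\beta$, and $u_r\le\pi(s)\le\omega/\beta$ on $B_r(y)$. Let $\mathcal G$ be the set of $z$ with $5w\le f(z)<5w(n+1)$ for which $u_r$ has mean at least $\beta^2\omega$ on $B_s(z)$. Integrating these means over $z$, and using $w/r\le K^{1-P}$, gives $|\mathcal G|\ge\beta^2|B_r|/2$.

Let $\sigma_j$ be the fraction of the sphere $\{f=t_j\}$ occupied by $\mathcal G$. By averaging, we can choose $t$ so that $\sum_j\sigma_j\ge\beta^2n/(2d)$.

The law of $\Psi_j$ is invariant under rotations about $y$. So in $\Psi_j$ the cluster of $y$ meets $\mathcal G\cap\{f=t_j\}$ with probability at least $\sigma_j\omega/2\ge\sigma_j\beta q/2$. By the covering fact we can choose $G_j\subset\mathcal G$ with $\sum_j\mathbb P(U_j)\ge\beta^5nq$. Lemma 4.5 now gives (H), and the induction is complete. ∎

### 4.6 Proof of Theorem 3.5

Choose a large $K\ge K_0$, and then $\varepsilon\in(0,1)$, such that
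$$N_d(2K^{-49}+K^{3dP}\varepsilon)\le\zeta_0.\tag{4.7}$$
Choose $\nu=\nu(d)$ so that any sphere of radius in $[1,5]$ is covered by $\nu$ unit balls centred on it. Fix $\eta\le1/(20P^2)$ with $K^{2P\eta}-1\le\varepsilon^\nu/4$. Set $\ell_0=K^{2P}$ and $r=\ell/K$. Lemmas 4.3 and 4.4 apply at this $r$.

Let $W$, $x'$ and $\Psi=\varphi+\Phi_{B_{10r}}$ be as in the definition of $\zeta(r)$. Put $\mathcal E=\{W\leftrightarrow B_r,\ W\not\leftrightarrow B_r(x')\}$. Take $f=2r-|\cdot|$ and $t=0$, and choose $G_j$ with $\mathbb P(\mathcal E\cap U_j)\ge\mathbb P(\mathcal E)/N_d$. Let $J$ consist of all centres, and put
$$T(z)=\big\{x\in S(z):\mathbb P\{x\leftrightarrow B_r(x')\text{ in }\Phi_{B_{6r}(z)}\mid\Phi_{Q(z)}\}\ge1-\varepsilon\big\}.$$

We first show that $z$ is rich with probability at least $1/K$. For $x\in B_s(z)$ put $p_x=\mathbb P(\mathcal A_\ell(x)\mid\Phi_{Q(z)})$, computed for the full process $\Phi$. By (4.1) and $V_s\le V_\ell$,
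$$\mathbb E[(\mu/V_s(x))^\xi(1-p_x);\mathcal A_s(x)]\le(K^{2P\eta}-1)\omega\le\varepsilon^\nu\omega/4.$$
So $\{p_x\ge1-\varepsilon^\nu\}$ has probability at least $3/4$ under $\tilde{\mathbb P}$ recentred at $x$. By (4.2) and Lemma 4.3(a),
$$\mathbb P\{x\in S(z),\ p_x\ge1-\varepsilon^\nu\}\ge\omega/5.$$

The sphere about $z$ through $x'$ is covered by $\nu$ rotations of $B_r(x')$ about $z$. If $p_x\ge1-\varepsilon^\nu$, then by Harris–FKG one of these balls is joined to $x$ in $\Phi_{B_{6r}(z)}$ with conditional probability at least $1-\varepsilon$. Rotation invariance gives $\mathbb E|T(z)|\ge\omega|B_s|/(5\nu)$. Lemma 4.3(b) and Paley–Zygmund now give the claimed probability.

Richness here depends only on $\Phi_{Q(z)}$, and $H_{j-1}$ is determined by $\Psi_{j-1}$. By (4.5) and Lemma 4.4,
$$\sum_j\mathbb P(U_j\setminus H_n)\le K\sum_j\mathbb P(I_j\setminus H_{j-1})\le2K^{-49}n.$$
For each centre $z$, (2.2) given $\Phi_{Q(z)}$ yields $\mathbb P(\mathcal E\cap\{W\leftrightarrow T(z)\})\le\varepsilon$. Thus $\mathbb P(\mathcal E\cap H_n)\le K^{3dP}\varepsilon$. Combining these bounds with (4.7) gives $\mathbb P(\mathcal E)\le\zeta_0$. ∎

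## 5 Proof of Theorem 3.1

### 5.1 Good blocks at a polynomial scale

**Lemma 5.1.** *There is $C_1=C_1(d)\ge1$ such that, for radii at most $b$ and $r\ge10b$, we have $\zeta(100r)\le(C_1\zeta(r))^2$.*

*Proof.* Take $W,x',\varphi$ as in the definition of $\zeta(100r)$. For $\rho\in\{350r,250r\}$, keep only the grains centred at distance at least $\rho-10r$ from $0$. Let $\mathcal E_\rho$ be the event that in this configuration $W\leftrightarrow\partial B_\rho$ but $W\not\leftrightarrow B_{100r}(x')$. The event defining $\zeta(100r)$ implies both events $\mathcal E_\rho$.

Cover $\partial B_\rho$ by boundedly many balls of radius $r$ centred on it. From each centre, boundedly many steps of length $3r$ on $\partial B_\rho$ lead to a point $y$ with $B_r(y)\subset B_{100r}(x')$. On $\mathcal E_\rho$, one of these steps goes from a ball joined to $W$ to a ball not joined to $W$. Hence $\mathcal E_\rho$ has probability at most $C_1\zeta(r)$, given the grains centred outside $B_{\rho+10r}$. Multiply the two bounds. ∎

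Fix $F\in\mathbf M(p,\Lambda)$ with $\theta=\theta(F)>0$. Put $\Theta=C_0/\theta$, where $C_0$ is sufficiently large in terms of $d,p,\Lambda$. In this subsection $c,C$ depend on $d,p,\Lambda$ but not on $C_0$, and $\kappa_1,\kappa_2$ depend only on $d,p$. Let $\Phi^b$ consist of the grains of radius at most $b$.

**Lemma 5.2.** *There are $b\ge\Theta$ and $R\in[10b,\Theta^{\kappa_1}]$ such that, for $\Phi^b$,*
$$\zeta(R)\le e^{-\Theta},\qquad\mathbb P\{0\leftrightarrow\partial B_{20R}\}\ge\theta/2.$$

*Proof.* Put $\sigma=(p-d)/(4d)$, $h=2d(1+\sigma)/\sigma$ and $\zeta_0=1/(eC_1^2)$. Take $\eta$ from Theorem 3.5, and set $b=\Theta^{10/(\sigma\eta)}$ and $\rho=b^{1+2\sigma}$. A grain of radius greater than $b$ meets $B_\rho$ with probability at most
$$C\rho^db^{-p}=Cb^{-2d\sigma}\le\theta/2.$$
So $0\leftrightarrow\partial B_\rho$ in $\Phi^b$ with probability at least $\theta/2$.

Rescale $\Phi^b$ by $1/b$. Its radius measure then has mass at most $M=\Lambda b^d$. At scale $b^\sigma$, the right side of (3.5) is at most $C_*\Lambda b^{-\sigma\eta/2}\le\theta/2$. Theorem 3.5 gives $\zeta(r)\le\zeta_0$ for some $r\in[10b,b^{1+\sigma}]$, in the original units.

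By Lemma 5.1, $\zeta(100^jr)\le\exp(-2^j)$. Take $R=100^jr$ with $\Theta\le2^j<2\Theta$. Then $20R\le20(2\Theta)^7b^{1+\sigma}\le\rho$. ∎

Let $\mathcal O(x)$ be the event that $x\leftrightarrow\partial B_{20R}(x)$ in $\Phi^b$. Let $\rho\ge100R$. Let $A$ be either $B_\rho$ or $\partial B_\rho$, and let $x,y\in A$ with $|x-y|\ge20R$. Then
$$\mathbb P\big(\mathcal O(x)\cap\{x\not\leftrightarrow B_R(y)\text{ in }\Phi^b_{A^{+50R}}\}\big)\le C\rho e^{-\Theta}.\tag{5.1}$$
To see this, cover $\partial B_{20R}(x)$ by boundedly many balls of radius $R$ centred on it. Join each centre to $y$ by at most $C\rho$ steps of length $3R$, staying in $A^{+40R}\setminus B_{10R}(x)$. Each step fails with probability at most $\zeta(R)$.

Next, for $100R\le\rho\le e^{\Theta/2}$ and all $x,y\in\partial B_\rho$,
$$\mathbb P\{x\leftrightarrow y\text{ in }\Phi^b_{(\partial B_\rho)^{+50R}}\}\ge\tau:=\Theta^{-\kappa_2}.\tag{5.2}$$
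Indeed, if $|x-y|\ge20R$, then (5.1) shows that $x\leftrightarrow\partial B_R(y)$ in this shell with probability at least $\theta/4$. For $z\in\partial B_R(y)$, rotation invariance shows that $y\leftrightarrow B_a(z)$ with probability at least $c\theta R^{-d}$. By Lemma 2.1 and Harris–FKG, a bound of the same form holds for $y\leftrightarrow z$. Now (2.2) gives the lower bound $c\theta^2R^{-d}$. For closer pairs, use a third point and Harris–FKG.

Put $N=\Theta^{\kappa_1+\kappa_2+2}$. For $v\in\mathbb Z^d$, let $B^v_j=B_{jdN}(Nv)$, and let $\square_v$ be the closed cube of side $N$ centred at $Nv$. Call $v$ *good* if $\Phi^{2R}_{B_6^v}$ has a cluster $\mathcal K_v$ such that:

1. $\mathcal K_v$ meets every ball of radius $2R$ contained in $B_5^v$;
2. $\mathcal K_v$ contains every point of $B_2^v$ that is joined in $\Phi^{2R}$ to the complement of $B_4^v$.

Otherwise $v$ is *bad*. These events depend only on the grains centred in $B_6^v$.

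**Lemma 5.3.** *Given $\varepsilon_0>0$, we have $\mathbb P_F\{v\text{ is bad}\}\le\varepsilon_0$ if $C_0$ is large enough.*

*Proof.* Take $v=0$. Condition on $\Phi^{2R}_{B_3^0}$, and let $x,x'$ be centres of two of its grains. There are at least $N/(200R)$ disjoint shells $(\partial B_\rho)^{+50R}$ in $B_4^0\setminus B_3^0$. Reveal them outwards.

Suppose that at some step both $x$ and $x'$ reach $\partial B_\rho$ with conditional probability at least $1/2$. By (2.2) and (5.2), each point of $\partial B_\rho$ is joined to $x'$ with probability at least $\tau/2$. A second use of (2.2) joins $x$ to $x'$ with probability at least $\tau/4$.

At every step, therefore, the event that both points reach $\partial B_\rho$ without being joined has conditional probability at most $1-\tau/4$. Sum over pairs. Except with probability $CN^{2d}e^{-\Theta}$, all points described in property 2 lie in one cluster of $\Phi^{2R}_{B_6^0}$.

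Now choose two groups of $\lceil\Theta\rceil$ points in $B_N$, all at mutual distance at least $50R$. The events $\mathcal O(x)$ for these points are independent. Except with probability $2e^{-C_0/2}$, one of them occurs in each group.

Fix an $R$-net of $B_5^0$. By (5.1), except with probability $CN^{d+2}e^{-\Theta}$, every chosen $x$ for which $\mathcal O(x)$ occurs is joined in $\Phi^b_{B_6^0}$ to $B_R(y)$ for all net points $y$ with $|y-x|\ge20R$. Two such points $x$ lie in the single cluster found above. That cluster then has property 1. ∎

### 5.2 An expansion in local functionals

Call sites of $\mathbb Z^d$ adjacent if their cubes intersect. We use two deterministic facts.

First, if $v,v'$ are adjacent and good, then $\mathcal K_v\cap\mathcal K_{v'}\neq\varnothing$. This is because $\mathcal K_{v'}$ meets both $B_2^v$ and the complement of $B_4^v$.

Second, suppose that $v$ is good and that $x\in\square_v$ is joined in $\Phi$ to the complement of $B_4^v$. Then $x$ is joined to $\mathcal K_v$ by grains meeting $B_6^v$. To check this, follow a path from $x$ until it leaves $B_4^v$. If it needs no grain of radius greater than $2R$, use property 2. Otherwise it meets a grain containing a ball of radius $2R$ in $B_5^v$, and property 1 applies.

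Choose an integer $k_L$ with $L\subset B_{k_L-4d}$. For $n\ge0$ put
$$\Gamma_n=\{v:|v|_\infty\le k_L\}\cup\{ie_1:0\le i\le k_L+n\}.$$
Then $L\cap B_4^v=\varnothing$ for $v\notin\Gamma_0$.

Let $\mathcal S_n$ be the set of sites reachable from $\Gamma_n$ by paths whose sites outside $\Gamma_n$ are all bad. It is connected, and its outer neighbours are good. By the usual path count, it is almost surely finite whenever sites are bad with probability at most $2\varepsilon_0$ and $\varepsilon_0=\varepsilon_0(d)$ is small.

Let $\mathcal H_n$ be the infinite component of $\mathbb Z^d\setminus\mathcal S_n$. Let $\chi_n$ be the indicator that $Z_L$ meets a cube of $\mathcal H_n$, and put $\chi_{-1}=0$. For finite $S\subset\mathbb Z^d$, let $U(S)$ be the union of the balls $B_6^v$ over the sites in or adjacent to $S$.

**Lemma 5.4.** *Suppose that all the sets $\mathcal S_n$ are finite. Then $(\chi_n)_{n\ge0}$ decreases to $\mathbf 1\{L\cap Z_\infty\ne\varnothing\}$. The functional*
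$$g_{n,S}=(\chi_n-\chi_{n-1})\mathbf 1\{\mathcal S_n=S\}$$
*depends only on the grains meeting $U(S)$, and it vanishes unless $|S\setminus\Gamma_n|\ge n-1$.*

*Proof.* For a component $H$ of $\mathbb Z^d\setminus\mathcal S_n$, let $\partial H$ be its set of sites adjacent to $\mathcal S_n$. The cubes of $H$ and the cubes of its complement form two closed connected sets covering $\mathbb R^d$. By unicoherence of $\mathbb R^d$, their intersection is connected. Hence $\partial H$ is connected, and so is $\bigcup_{v\in\partial H}\mathcal K_v$.

If $\chi_n=1$, take a path in $Z_L$ from $L$, stopped on first meeting a cube of $\mathcal H_n$. If it enters the cubes of a finite component $H$, its first and last visits to them lie in cubes of $\partial H$. By the two facts above, the intervening piece can be replaced by a path in grains meeting $U(\mathcal S_n)$. Do this successively along the path. The remaining pieces lie in cubes of $\mathcal S_n$.

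Thus $\chi_n$ can be computed from the grains meeting $U(\mathcal S_n)$. The event $\{\mathcal S_n=S\}$ is determined by the grains meeting $U(S)$. On that event, so is $\mathcal S_{n-1}\subset S$. This proves the locality of $g_{n,S}$.

If $\chi_n=1$, then $Z_L$ contains $\mathcal K_v$, and hence meets $\square_v$, for every $v\in\partial\mathcal H_n$. One such site has first coordinate greater than $n$. Since the sets $\mathcal H_n$ decrease, the stated convergence follows.

Finally, suppose that $\chi_{n-1}=1$ and $\chi_n=0$. Then $\partial\mathcal H_{n-1}$ is disjoint from $\mathcal H_n$. For $k_L<i\le k_L+n-1$, the half-line $\{ie_1+je_2:j\ge1\}$ meets $\partial\mathcal H_{n-1}$. It must therefore meet $\mathcal S_n$. These $n-1$ half-lines are disjoint and avoid $\Gamma_n$. ∎

*Proof of Theorem 3.1.* Let $G\in\mathbf M_{\mathbb C}$ satisfy
$$\|G\|<\varepsilon_0/|B_{6dN}|.\tag{5.3}$$
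This radius has the form $c\,\theta^\kappa$. The grains meeting a given ball $B_6^v$ have mass at most $\varepsilon_0$ under $dx\,|G|(dr)$. So a site is bad with probability at most $2\varepsilon_0$ under $\mathbb P_{F+|G|}$. The same holds under $\mathbb P_{F+G}$ when $F+G\in\mathbf M$. In that case Lemma 5.4 gives
$$\theta_L(F+G)=\sum_{n\ge0}\sum_S\mathbb E_{F+G}\,g_{n,S}.\tag{5.4}$$

Let $\nu_G$ be the restriction of $dx\,G(dr)$ to the set $\mathbb X_S$ of grains meeting $U(S)$. Define
$$e_{n,S}(G)=e^{-\nu_G(\mathbb X_S)}\sum_{j\ge0}\frac1{j!}\int\mathbb E_F\,g_{n,S}(\Phi+\delta_{z_1}+\dots+\delta_{z_j})\,\nu_G^{\otimes j}(dz).$$
This is an entire function on $\mathbf M_{\mathbb C}$. It equals $\mathbb E_{F+G}\,g_{n,S}$ when $F+G\in\mathbf M$, by the series formula for a finite Poisson process and the binomial theorem. Taking absolute values inside the series gives
$$|e_{n,S}(G)|\le e^{2|\nu_G|(\mathbb X_S)}\,\mathbb E_{F+|G|}|g_{n,S}|.$$

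Put $m=|S\setminus\Gamma_n|$. Nonzero terms have $n\le m+1$, so $|S|\le|\Gamma_0|+2m+1$. On $\{\mathcal S_n=S\}$, all $m$ sites of $S\setminus\Gamma_n$ are bad. The range of dependence of these events depends only on $d$. Hence, with $c,C$ depending only on $d$,
$$|e_{n,S}(G)|\le C^{|S|}(2\varepsilon_0)^{cm}.$$
There are at most $C^j$ connected sets of $j$ sites containing $0$. After enlarging $C$, the suprema of the $|e_{n,S}|$ over the ball (5.3) therefore sum to at most
$$\sum_{m\ge0}(m+2)\,C^{|\Gamma_0|+2m+1}(2\varepsilon_0)^{cm}=:C_L.$$
This is finite for small $\varepsilon_0=\varepsilon_0(d)$. So $\sum_{n,S}e_{n,S}$ is holomorphic on (5.3) and bounded by $C_L$. By (5.4) it is the required extension. ∎

## 6 Proofs of Theorem 3.3 and Proposition 3.4

*Proof of Theorem 3.3.* For (3.3), we may assume that $\theta(F)\ge\theta(F')$ and $x:=\|F-F'\|\le1$. Let $\varrho=c\,\theta(F)^\kappa$ be the radius in (3.1). If $x^{1/2}<\varrho$, the Schwarz lemma gives
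$$|\theta_L(F)-\theta_L(F')|\le2C_Lx/\varrho\le2C_Lx^{1/2}.$$
Otherwise $\theta(F)\le Cx^{\alpha}$, and (2.1) bounds both $\theta_L(F)$ and $\theta_L(F')$ by $Cx^\alpha$.

If $\theta(F')=0$, then $F\wedge F'$ lies in $\mathbf M(p,\Lambda)$, does not percolate, and is at least as close to $F$ as $F'$ is. So (3.3) gives the upper bound in (3.4).

For the lower bound, assume $\theta(F)>0$. Let $F^b$ be the restriction of $F$ to $(0,b]$, with $b\ge1$. Last, Penrose and Zuyev (2017, Section 6) show that $y(t)=\theta_{B_b}(tF^b)$ satisfies
$$y\le y^2+t\,y\,y'\qquad\text{for }t>t_c(F^b).$$
Thus $t(1-y(t))$ is nonincreasing in this range. Together with (2.1), this gives
$$1-t_c(F^b)\le\theta_{B_b}(F^b)\le Cb^d\theta(F).$$
Since $tF^b$ does not percolate for $t<t_c(F^b)$,
$$\Delta(F)\le\|F-F^b\|+(1-t_c(F^b))_+\|F\|\le\Lambda b^{d-p}+C\Lambda b^d\theta(F).$$
Take $b=\theta(F)^{-1/p}$ and use $\theta_L\ge\theta$.

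The last assertion of the theorem follows from $\Delta(tF)\le(t-t_c)\|F\|$ for $t\ge t_c$. ∎

*Proof of Proposition 3.4.* We use the renormalisation of Gouéré (2008). For $F\in\mathbf M$, let $q(R)$ be the probability that $B_R\leftrightarrow\partial B_{2R}$ in $\Phi^R$. Put $m(R)=\int_{(R,\infty)}r^dF(dr)$. For some $C=C(d)$,
$$q(100R)\le Cq(R)^2+Cm(R),\qquad\theta(F)\le q(R)+Cm(R).$$
For the first inequality, suppose that no grain with radius in $(R,100R]$ meets $B_{200R}$. A crossing at scale $100R$ then contains two independent crossings at scale $R$, near $\partial B_{110R}$ and $\partial B_{190R}$. Iterating, we find that
$$q(R)\le\frac1{2C}\ \text{ and }\ m(R)\le\frac1{4C^2}\quad\text{imply}\quad\theta(F)=0.\tag{6.1}$$

Let $F_1=\delta_1$, $R_1=1$ and $\varepsilon=1/(4C^2t_c(F_1))$. Given $F_j$, supported on $(0,R_j]$, put $t_j^\pm=(1\pm e^{-j^2})t_c(F_j)$.

For bounded radii, subcritical connection probabilities decay exponentially (Ziesche 2018). So there is $R'\ge R_j$ with $q(R')\le1/(2C)$ for the measure $t_j^-F_j$. Choose $R_{j+1}>R'$ so large that $\theta_{B_{R_{j+1}/2}}(t_j^+F_j)\ge1/2$, and set
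$$F_{j+1}=F_j+\varepsilon2^{-j}R_{j+1}^{-d}\,\delta_{R_{j+1}}.$$
Let $F=\lim_jF_j\in\mathbf M$. By (6.1), $t_c(F)\ge t_j^-$ for all $j$. Hence
$$0<t_j^+-t_c(F)\le2t_c(F_1)e^{-j^2}.$$
Under $\mathbb P_{t_j^+F}$, a grain of radius $R_{j+1}$ covers $B_{R_{j+1}/2}$ with probability at least $c2^{-j}$, independently of the smaller grains. So $\theta(t_j^+F)\ge c2^{-j-1}$, which proves the proposition. ∎

## 7 Final remarks

The exponent $\kappa$ produced here is large, and we do not determine its best value. For nonempty $L$, the Taylor series at $t>t_c$ cannot represent $\theta_L$ below $t_c$, where $\theta_L$ vanishes. The best one could hope for along a ray is therefore a disc of radius comparable to $t-t_c$, which would give (3.2) with $\kappa=1$. This remains open.

For $d<p<5d-3$, our derivative bounds are in terms of $\theta(tF)$ or $\Delta(tF)$. Any power-law lower bound on $\theta(tF)$ would turn them into bounds of the form (3.2).

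Holomorphy without a rate survives at $p=d$. In Section 5, the lower bounds on connection probabilities may come from any percolating measure $F_1\le F$ in $\mathbf M(p,\Lambda)$. The rest of that section needs only that $F\in\mathbf M$ has total mass at most $\Lambda$. It then gives the radius $c\,\theta(F_1)^\kappa$. Dembin and Tassion (2022) proved that $t_c(F^b)\to t_c(F)$ as $b\to\infty$ for every nonzero $F\in\mathbf M$. Taking $F_1=F^b$, we conclude that $\theta_L$ has a holomorphic extension near every $F\in\mathbf M$ with $t_c(F)<1$.

Rotation invariance enters essentially in the proof of (H). It would be interesting to obtain Theorem 3.1 for grains whose law is not isotropic.
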